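\documentclass[10pt]{article}
\usepackage{amsfonts,amsmath,amsthm,url}

\DeclareMathOperator{\tr}{trace}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pen}{pen}
\DeclareMathOperator{\odd}{odd}
\DeclareMathOperator{\err}{err}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}

\title{On the size of semidefinite programming relaxations that approximate the metric traveling salesman problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every semidefinite programming (SDP) relaxation of the metric traveling salesman problem (TSP) on $n$ cities of size at most $\exp(cn/\log^2 n)$ has an integrality gap larger than $36/35$. Here $c>0$ is an absolute constant. The relaxation may use arbitrary auxiliary variables and coefficients, and no complexity assumption is made. The size bound is optimal up to the factor $\log^2 n$ in the exponent.

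To our knowledge, no superpolynomial size bound was known for approximating the metric TSP within a constant factor, even by linear programs.
\end{abstract}

\noindent {\bf Keywords:} traveling salesman problem, semidefinite programming, integrality gap, extended formulations, positive semidefinite rank

\vspace{0.3cm} \noindent {\bf AMS classification:} 90C22, 90C27, 68Q17

\section{Introduction}

An instance of the metric TSP is a symmetric $n\times n$ matrix $D$, with zero diagonal and positive off-diagonal entries, that satisfies the triangle inequality. We call such a matrix a \emph{metric}. A tour $H$ with adjacency matrix $X_H$ has length $D(H)=\frac12\tr(DX_H)$, and $TSP(D)$ denotes the minimum length of a tour. We study lower bounds on $TSP(D)$ of the following general form.

\begin{definition}\label{def:relax}
An \emph{SDP relaxation of size $r$} for $n$ cities consists of
\begin{itemize}
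\item[(1)] the intersection $\cR$ of an affine space with the cone of $r\times r$ positive semidefinite matrices;
\item[(2)] a matrix $Y_H\in\cR$ for each tour $H$;
\item[(3)] for each metric $D$, an affine function $\ell_D$ such that $\ell_D(Y_H)=D(H)$ for all $H$.
\end{itemize}
The resulting bound is $\cR(D):=\inf_{Y\in\cR}\ell_D(Y)$. The \emph{integrality gap} is the least $\alpha$ such that $TSP(D)\le\alpha\,\cR(D)$ for all metrics $D$.
\end{definition}

This is the usual extended formulation model \cite{Yan,BFPS,LRS}. It covers linear programming (LP) relaxations with $r$ inequalities, and systems of linear matrix inequalities whose orders add up to $r$.

The Held-Karp LP has a formulation of polynomial size. Its gap is at least $4/3$ and at most $3/2$ \cite{Wolsey}, and the upper bound is now known to be strict \cite{KKO}. De Klerk, Pasechnik and Sotirov \cite{dKPS} found an SDP relaxation that is incomparable with the Held-Karp LP. They asked for its gap on metric instances, in the hope that SDP would improve the approximation results for this problem. Gutekunst and Williamson \cite{GW} showed that this particular gap is unbounded, and Cheung \cite{Cheung} showed that a fixed number of semidefinite lift-and-project rounds leaves the gap of the Held-Karp LP at $4/3$ or more. Such results do not exclude that some other SDP of polynomial size has a gap arbitrarily close to $1$.

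Hardness of approximation excludes this only conditionally, and only for relaxations that can be written down and solved efficiently. The NP-hardness threshold has been raised from $220/219$ \cite{PV} to $123/122$ \cite{KLS}, $117/116$ \cite{CC} and $111/110$ \cite{NRT}.

Unconditional size bounds are known for \emph{exact} descriptions of the TSP polytope: see \cite{Yan,FMPTW,Rothvoss} for LP, and \cite{LRS} for SDP. An exponential SDP bound was recently given for the perfect matching polytope \cite{OpenAI}. For the metric TSP, these results concern only relative errors that tend to zero with $n$. For constraint satisfaction problems, on the other hand, constant-factor lower bounds are available \cite{LRS}, and Kothari and Lin \cite{KL} have just extended them to size $\exp(\Omega(n/\log^2n))$.

The known reductions do not transfer the latter bounds to the TSP. In Definition \ref{def:relax} the matrix $Y_H$ may not depend on $D$, whereas the tour that a reduction builds from an assignment depends on the instance. The hard instances of \cite{LRS,KL} are hidden among a much larger set of potential constraints, and including a gadget for each of these destroys the relative gap.

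\subsection*{Main results and outline of this paper}

\begin{theorem}\label{th:main}
There is a constant $c>0$ such that, for all sufficiently large $n$, every SDP relaxation for $n$ cities of size at most $\exp(cn/\log^2n)$ has integrality gap larger than $36/35$.

More precisely, there is a family of metrics $D_b$, depending only on $n$, such that every relaxation of this size satisfies $\cR(D_b)<\frac{35}{36}\,TSP(D_b)$ for all but a fraction $\exp(-cn/\log^2n)$ of the indices $b$.
\end{theorem}

The index $b$ is the right-hand side of a fixed sparse system $Ax=b$ over $\F$. We define the metrics in Section \ref{sec:family}. In Section \ref{sec:long} we show that all tours are long for almost every $b$. In Section \ref{sec:short} we construct tours $H_x$ whose length under $D_b$ is controlled by the Hamming distance from $b$ to $Ax$. A good relaxation therefore yields a positive semidefinite factorization of a shifted matrix of Hamming distances. Sections \ref{sec:smooth} and \ref{sec:size} show that such a factorization must be large. The consequences for known relaxations are given in Section \ref{sec:known}.

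Several ingredients come from earlier work. Forcing edges by subdivision, and tying two paths together by a pair of forced edges, are ideas from \cite{Lampis,KLS}. Where those papers use amplifier graphs, we use a first moment argument for the whole instance, in the spirit of Trevisan's random degree reduction \cite{Trevisan}. The multiscale decomposition in Section \ref{sec:smooth} is due to Kothari and Lin \cite[Section 3.1]{KL}. We prove it in full, since we need a different conclusion from it: approximation by a polynomial that is positive semidefinite at every point.

\subsection*{Notation}

We write $\cS_r^+$ for the cone of $r\times r$ positive semidefinite matrices, $\preceq$ for the associated order, and $\|\cdot\|_F$ for the Frobenius norm. Hamming distance is denoted by $\dist$. When convenient, we identify $\F^m$ with $\{\pm1\}^m$ through $u\mapsto(-1)^u$.

A matrix-valued function on $\{\pm1\}^m$ is a multilinear polynomial $F(y)=\sum_{\sigma}\hat F(\sigma)\prod_{i\in\sigma}y_i$, and \emph{degree} refers to this expansion. We put $\|F\|_p=(\E\|F(y)\|_F^p)^{1/p}$, where $y$ is uniform. The \emph{noise operator} $P_t$ multiplies $\hat F(\sigma)$ by $e^{-t|\sigma|}$. Equivalently, $P_tF(y)=\E F(y')$, where the $y_i'\in\{\pm1\}$ are independent with means $e^{-t}y_i$. Thus $P_t$ preserves positive semidefiniteness, and increases neither the degree nor any of the norms $\|\cdot\|_p$.

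\section{A family of metric instances}
\label{sec:family}

Throughout, $n$ is sufficiently large and
\[
\delta=10^{-6},\qquad K=10^6,\qquad N=10^9,\qquad m=\left\lfloor \frac{n}{12(K+1)N}\right\rfloor,\qquad T=6Nm .
\]

\subsection*{The linear system}

The first lemma is the standard expansion property of random sparse systems; cf.\ \cite{Schoenebeck}.

\begin{lemma}\label{lem:A}
There is a constant $\gamma>0$ such that, for all large $m$, there is a matrix $A\in\F^{m\times\nu}$ with $\nu\le\delta^2m$, with three ones in each row and no zero column, in which every set of at most $\gamma m$ rows is linearly independent.
\end{lemma}
\proof
Let $\nu=\lfloor\delta^2m\rfloor$, and choose the rows independently and uniformly among the vectors with three ones. If $j$ rows sum to zero, their ones lie in some set of $u=\lfloor3j/2\rfloor$ columns. For $j\le\gamma m$, the probability that there are $j$ such rows is at most
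\[
\binom mj\binom\nu u\left(\frac u\nu\right)^{3j}\le\left(\frac{em}{j}\right)^j\left(\frac{eu}{\nu}\right)^{3j/2}\le\left(C\sqrt{j/m}\right)^j,
\]
where $C$ depends only on $\delta$. For small $\gamma$ these bounds sum to less than $1$. Finally, delete the zero columns. \qed

\vspace{0.3cm}
Fix such an $A$. We refer to its rows as equations and to its columns as variables. A vector $b\in\F^m$ is \emph{far} if $\dist(b,Ax)\ge(\frac12-\delta)m$ for all $x\in\F^\nu$. By Hoeffding's inequality, the fraction of vectors that are not far is at most
\begin{equation}\label{eq:far}
2^\nu e^{-2\delta^2m}\le e^{-\delta^2m}.
\end{equation}

\subsection*{The graphs $G_b$}

A \emph{square} has two inner corners $p,q$ and two outer corners $p',q'$; see Figure \ref{fig:square}. The pairs $p,q$ and $p',q'$ are joined by \emph{cables}. A cable is a path of total length $1$ that consists of $K$ equal edges. The edges $pp'$ and $qq'$ have length $\frac12$ and are called \emph{rungs}.

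\begin{figure}[h!]
\begin{center}
\setlength{\unitlength}{1mm}
\begin{picture}(90,34)
\put(5,5){\line(1,0){25}} \put(60,5){\line(1,0){25}}
\put(30,5){\line(0,1){27}} \put(60,5){\line(0,1){27}}
\put(30,5){\circle*{1.8}} \put(60,5){\circle*{1.8}}
\put(30,17){\circle*{1.8}} \put(60,17){\circle*{1.8}}
\put(29,0.5){$p$} \put(59,0.5){$q$} \put(25,16.5){$p'$} \put(62,16.5){$q'$}
\put(10,1){\small link} \put(73,1){\small link}
\put(21.5,10){\small rung} \put(61.5,10){\small rung}
\put(24,26){\small leg} \put(61.5,26){\small leg}
\put(41,7){\small cable} \put(41,19){\small cable}
\linethickness{1.6pt}
\put(30,5){\line(1,0){30}} \put(30,17){\line(1,0){30}}
\end{picture}
\caption{A square with its links and legs.\label{fig:square}}
\end{center}
\end{figure}

Suppose that the variable $v$ occurs in $\deg(v)$ equations. Its \emph{necklace} consists of $t_v=2N\deg(v)$ squares in cyclic order, so that there are $T$ squares in total. The corner $q$ of the $i$th square is joined to the corner $p$ of the next square by a \emph{link} of length $1$, whose \emph{sign} is $i\bmod2$. At each outer corner there starts a \emph{leg} of length $1$. The leg at $p'$ gets the sign of the link at $p$, and the leg at $q'$ gets the sign of the link at $q$. Thus $v$ has $t_v$ legs of each sign.

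For each equation $e$, each variable $v$ of $e$ and each sign $s\in\F$, create $2N$ \emph{slots} of type $(e,v,s)$. A \emph{wiring} consists of one bijection for each pair $(v,s)$, from the legs of $v$ with sign $s$ to the $t_v$ slots of the types $(\,\cdot\,,v,s)$. A \emph{random wiring} chooses these bijections uniformly and independently. The same wiring will be used for all $b$.

For each equation $e$ and each $a\in\F$, fix a partition of the $12N$ slots of $e$ into $4N$ triples. We require that each triple contains one slot of each variable of $e$, and that each of the four sign triples with sum $a$ occurs $N$ times.

To obtain $G_b$, use the partition with $a=b_e$ for each $e$. Each triple becomes a new vertex, called a \emph{junction}, where the three legs wired to its slots end. Every junction is joined to one further vertex, the \emph{hub}, by a \emph{spoke} of length $4$.

The \emph{cities} are the vertices of the cables, including the corners. There are $2(K+1)T\le n$ of them, and we divide one cable more finely to get exactly $n$. The set of cities does not depend on $b$. We define $D_b$ as the matrix of shortest path distances in $G_b$ between the cities.

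\section{Long tours for far right-hand sides}
\label{sec:long}

A \emph{pattern} $\omega$ assigns a bit to each link and each leg, such that the four bits at each square have an even sum. Table \ref{tab:pen} assigns a penalty to each square, and $\pen(\omega)$ is the sum of these penalties. Let $\odd(\omega)$ be the number of junctions of $G_b$ whose three legs carry bits with an odd sum. The set of patterns and the function $\pen$ do not depend on the wiring.

\begin{table}[h!]
\begin{center}
{\small
\begin{tabular}{|c|c|c|l|c|c|} \hline
links & legs & outside & the two options for $O$ inside the square & inside & penalty\\ \hline\hline
$10$ & $10$ & $3/2$ & both cables and $qq'$; or $pp'$ & $\ge5/2$ & $0$\\ \hline
$10$ & $01$ & $3/2$ & inner cable and $qq'$; or outer cable and $pp'$ & $7/2$ & $1$\\ \hline
$00$ & $00$ & $0$ & the whole square; or nothing & $\ge5$ & $1$\\ \hline
$00$ & $11$ & $2$ & outer cable; or inner cable and both rungs & $4$ & $2$\\ \hline
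$11$ & $00$ & $1$ & inner cable; or outer cable and both rungs & $4$ & $1$\\ \hline
$11$ & $11$ & $3$ & both cables; or both rungs & $\ge2$ & $1$\\ \hline
\end{tabular}}
\caption{The states of a square, up to left-right reflection. The three middle columns are explained in the proof of Lemma \ref{lem:pattern}.\label{tab:pen}}
\end{center}
\end{table}

\begin{lemma}\label{lem:pattern}
For every tour $H$ there is a pattern $\omega$ such that
\[
D_b(H)\ge(4-4/K)T-2+\pen(\omega)+4\odd(\omega).
\]
\end{lemma}
\proof
Expand $H$ into a closed walk in $G_b$ of length $D_b(H)$, and let $O$ be the set of edges that are used an odd number of times. Every cut contains an even number of edges of $O$. Hence the links and legs in $O$ define a pattern $\omega$, and $O$ contains $\odd(\omega)$ spokes.

Each cable is contained in $O$ or disjoint from $O$. In the second case at most one of its edges is unused, since the walk visits all its vertices. The walk then spends at least $2-2/K$ on this cable.

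We call a square an \emph{island} if none of its links and legs is in $O$. In any other square, we call a cable an island if none of its vertices meets $O$. The islands are disjoint, and no edge leaving an island is in $O$. Contract each island, and take a rooted spanning tree of the contracted walk. Every island, except possibly the root, gets its own parent edge, which the walk uses at least twice. This edge is not part of a cable. It has length $1$ if the island is a square, and at least $\frac12$ if the island is a cable.

Now charge each square as follows. The \emph{outside} charge is $1$ for each of its legs in $O$ and $\frac12$ for each of its links in $O$. The \emph{inside} charge is $\frac12$ for each rung in $O$, $1$ for each cable in $O$, and $2$ for each other cable. We add $2$ to the inside charge if the square is an island, and $1$ if one of its cables is an island. By the above, $D_b(H)$ is at least the total charge plus $4\odd(\omega)-4T/K-2$.

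Given $\omega$, parity at the corners leaves two options for $O$ inside a square. They are listed in Table \ref{tab:pen}, together with the charges. In the fourth and fifth rows, the first option makes the other cable an island. In each row the two charges add up to at least $4$ plus the penalty. \qed

\begin{theorem}\label{th:long}
Let $b$ be far. For a random wiring, $TSP(D_b)\ge4.1143\,T$ with probability at least $1-e^{-T/20000}$.
\end{theorem}
\proof
Put $z=1/20$. We will bound $Z:=\sum_\omega z^{\pen(\omega)}\,\E z^{4\odd(\omega)}$, where the expectation is over the wiring.

\emph{The junctions.} Fix $\omega$. Let $\mu_{v,s}$ be the mean of $(-1)^{\omega}$ over the legs of $v$ with sign $s$, and write
\[
\mu_{v,s}=\beta_v+(-1)^s\xi_v,\qquad \beta_v,\xi_v\in[-1,1].
\]
The wiring places on the slots of $(v,s)$ a uniformly random bit string of length $t=t_v$ with a prescribed number $j$ of ones. Each such string has probability
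\[
\binom tj^{-1}\le(t+1)\left(\frac jt\right)^j\left(1-\frac jt\right)^{t-j},
\]
because $j$ is the most likely value of a binomial variable with parameters $t$ and $j/t$. At the cost of a factor $\prod_v(t_v+1)^2$, we may therefore assume that all slots carry independent bits, with the same means as before.

The junctions are then independent. Let $\mu$ be the product of the three numbers $\mu_{v,s}$ at a junction. This junction contributes the factor
\[
\frac{1+\mu}2+z^4\,\frac{1-\mu}2\le\frac12\exp(\mu+2z^4).
\]
Over the junctions of an equation $e$ with variables $u,v,w$, the numbers $\mu$ sum to
\[
4N\left(\beta_u\beta_v\beta_w+(-1)^{b_e}\xi_u\xi_v\xi_w\right).
\]
The function $\sum_e(-1)^{b_e}\xi_u\xi_v\xi_w$ is multilinear. At the point $\xi_v=(-1)^{x_v}$ it equals $m-2\dist(b,Ax)\le2\delta m$, so it is at most $2\delta m$ on all of $[-1,1]^\nu$. Moreover, $3\beta_u\beta_v\beta_w\le|\beta_u|^3+|\beta_v|^3+|\beta_w|^3$. Since there are $4Nm=\frac23T$ junctions, we get
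\begin{equation}\label{eq:Z}
Z\le2^{-2T/3}\,e^{\frac43(\delta+z^4)T}\prod_v(t_v+1)^2Z_v,\qquad
Z_v:=\sum_{\omega_v}z^{\pen(\omega_v)}e^{\frac23t_v|\beta_v|^3},
\end{equation}
where $\omega_v$ runs over the patterns on the necklace of $v$.

\emph{The necklaces.} Write $t=t_v$ and $\beta=\beta_v$. Each square contributes to $t\beta$ one minus the number of its legs that carry a $1$. Hence Table \ref{tab:pen} gives, for $\lambda>0$,
\[
\sum_{\omega_v}z^{\pen(\omega_v)}\lambda^{t\beta}=\tr M(\lambda)^t,\qquad
M(\lambda)=\begin{pmatrix}z\lambda+z^2/\lambda&1+z\\1+z&z\lambda+z/\lambda\end{pmatrix},
\]
where the rows and columns are indexed by the bits on the two links of a square. The spectral radius of $M(1)$ is
\[
0.07625+\sqrt{1.05^2+0.02375^2}<1.12652<e^{0.1192}.
\]
The row sums of $M(3)$ and $M(1/3)$ are at most $73/60<e^{0.1962}$.

For $0\le u\le1$ we have $\frac23u^3\le\max\{0.0003,\;u\ln3-0.08\}$. Indeed, the first bound holds on $[0,0.075]$. The second holds at $u=0.075$ and at $u=1$, and hence in between by convexity. Consequently
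\[
Z_v\le e^{0.0003t}\tr M(1)^t+e^{-0.08t}\left(\tr M(3)^t+\tr M(1/3)^t\right)\le6e^{0.1195t}.
\]

\emph{Conclusion.} Since $t_v\ge2N$, we have $6(t_v+1)^2\le e^{0.00001t_v}$. Also $\frac43(\delta+z^4)<0.00001$ and $\frac23\ln2>0.46209$. Thus (\ref{eq:Z}) gives $Z\le e^{-0.34257T}$. Put $\theta=0.11432$, so that $\theta\ln20<0.34248$. By Markov's inequality, the probability that some pattern has $\pen(\omega)+4\odd(\omega)\le\theta T$ is at most
\[
z^{-\theta T}Z\le e^{-T/20000}.
\]
If there is no such pattern, then Lemma \ref{lem:pattern} gives $TSP(D_b)\ge(4+\theta-4/K)T-2\ge4.1143\,T$. \qed

\section{Tours associated with assignments}
\label{sec:short}

Let $x\in\F^\nu$. We say that a link, leg or slot of the variable $v$ with sign $s$ is \emph{on} if $x_v+s=1$. At each square exactly one link and one leg are on, and they are on the same side.

Let $O_x$ be the subgraph of $G_{Ax}$ formed by the links and legs that are on, all the cables, and in each square the rung on the side that is not on. Every city has degree $2$ in $O_x$. Every junction has degree $0$ or $2$, since the signs at a junction of $e$ sum to $(Ax)_e$. Thus $O_x$ is a disjoint union of cycles of total length $4T$. These cycles cover the cities, and each of them passes through a junction. Let $\kappa(x)$ be their number.

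\begin{lemma}\label{lem:wiring}
There is a wiring such that $TSP(D_b)\ge4.1143\,T$ for all far $b$, and $\kappa(x)\le\delta T/4$ for all $x$.
\end{lemma}
\proof
Fix $x$ and take a random wiring. The junctions of $G_{Ax}$ define a fixed perfect matching on the slots that are on. The paths of $O_x$ through the necklace of $v$ pair up the $t_v$ legs of $v$ that are on. Through the wiring, they define a uniformly random perfect matching on the corresponding slots, independently for different $v$. The number $\kappa(x)$ counts the cycles in the union of the fixed and the random matchings.

Reveal the random matchings one pair at a time. Suppose that we reveal the partner of a slot of $v$ when $j$ such slots remain. At most one of the $j-1$ candidates closes a cycle. Hence
\[
\E\,2^{\kappa(x)}\le\prod_v\ \prod_{j=2,4,\ldots,t_v}\frac j{j-1}\le\prod_vt_v\le2^{\delta T/8},
\]
where the last step uses $t_v\ge2N$. So $\kappa(x)>\delta T/4$ has probability at most $2^{-\delta T/8}$. Together with Theorem \ref{th:long}, the probability that the wiring fails is at most $2^me^{-T/20000}+2^\nu2^{-\delta T/8}<1$. \qed

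\vspace{0.3cm}
We fix such a wiring from now on. For each $x$, delete one junction from each cycle of $O_x$. Concatenate the resulting paths in some cyclic order, and skip the remaining junctions. This gives a tour $H_x$, which does not depend on $b$.

\begin{lemma}\label{lem:slack}
The function
\[
U(b,x):=(4+2\delta)T+32N\dist(b,Ax)-D_b(H_x)
\]
is a sum of at most $2n^2$ products $g(b)h(x)$ of nonnegative functions.
\end{lemma}
\proof
Any two outer corners are at distance at most $10$ in every $G_b$, via the hub. We give each step of $H_x$ a label, and a \emph{nominal length} that bounds its length under $D_b$ from above.
\begin{itemize}
\item[(i)] A step along a link, rung or cable edge has the label (i). Its nominal length is the length of that edge.
\item[(ii)] A step that skips a junction of an equation $e$ has the label (ii,\,$a$), where $a=(Ax)_e$. Its nominal length is $2$ if $b_e=a$, because the two legs then also meet in $G_b$. Otherwise its nominal length is $10$.
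\item[(iii)] Each of the $\kappa(x)$ steps that join two paths has the label (iii) and nominal length $10$.
\end{itemize}
The nominal length depends only on the pair of cities, the label and $b$. Let $n_e(x)\le4N$ be the number of steps of kind (ii) that belong to $e$. The nominal lengths sum to
\[
4T+8\kappa(x)+8\sum_{e\,:\,b_e\ne(Ax)_e}n_e(x).
\]
Their sum exceeds $D_b(H_x)$ by a sum over at most $4\binom n2$ labeled pairs of cities. Each term is the indicator that $H_x$ uses the labeled pair, times the nonnegative difference between its nominal length and its length under $D_b$. What remains of $U(b,x)$ is
\[
\left(2\delta T-8\kappa(x)\right)+8\sum_e\sum_{a\in\F}\mathbf 1[b_e\ne a]\cdot\mathbf 1[(Ax)_e=a]\left(4N-n_e(x)\right).
\]
This consists of $2m+1\le2n$ further products of the required form. \qed

\section{Polynomial approximation of positive semidefinite functions}
\label{sec:smooth}

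The Fourier coefficients of $P_\eps F$ decay exponentially, so $P_\eps F$ is close to its low-degree part. That part need not be positive semidefinite. In this section we show that a slightly larger degree restores this property.

\begin{theorem}\label{th:smooth}
For each $\eps>0$ there is a constant $C_\eps$ with the following property. Let $k=2^h\ge2$, and let $F:\{\pm1\}^m\to\cS_r^+$ satisfy $F\preceq I$. Then there is a function $\Phi:\{\pm1\}^m\to\cS_r^+$ of degree at most $C_\eps kh^2$ such that
\[
\|P_\eps F-\Phi\|_2\le7r\,2^{-k}.
\]
\end{theorem}

\subsection*{Two identities}

Let $V=F^{1/2}$, and let $\partial_\sigma$ denote the partial derivative of a multilinear polynomial with respect to the variables in $\sigma$. For $t>0$ put
\[
V_\sigma^t=(1-e^{-2t})^{|\sigma|/2}P_t\partial_\sigma V,\qquad W_j^t=\sum_{|\sigma|=j}(V_\sigma^t)^2\succeq0 .
\]
Let $y'$ be as in the definition of $P_t$. The variables $\phi_i=(y_i'-e^{-t}y_i)/\sqrt{1-e^{-2t}}$ are independent, with mean $0$ and variance $1$. Taylor's formula at the point $e^{-t}y$ gives $V(y')=\sum_\sigma V_\sigma^t(y)\prod_{i\in\sigma}\phi_i$. Therefore
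\begin{equation}\label{eq:id1}
P_t(V^2)=\sum_\sigma(V_\sigma^t)^2=\sum_jW_j^t .
\end{equation}

This identity holds for every function $V$ with symmetric values. Apply it to $V_\alpha^t$, which does not depend on the variables in $\alpha$, and use $\partial_\sigma P_t=e^{-t|\sigma|}P_t\partial_\sigma$. With $\vartheta=1/(1+e^{-2t})\ge\frac12$, we find
\[
P_t\left((V_\alpha^t)^2\right)=\sum_{\sigma\,:\,\sigma\cap\alpha=\emptyset}\vartheta^{|\alpha|}(1-\vartheta)^{|\sigma|}\,(V_{\alpha\cup\sigma}^{2t})^2 .
\]
Let $\mathrm{Bin}(j,\vartheta)$ denote a binomial random variable. For any weights $w(j)$ it follows that
\begin{equation}\label{eq:id2}
P_t\sum_jw(j)W_j^t=\sum_j\tilde w(j)W_j^{2t},\qquad\tilde w(j):=\E\,w(\mathrm{Bin}(j,\vartheta)).
\end{equation}

\subsection*{Proof of Theorem \ref{th:smooth}}

Put $\tau=\eps/(2k)$, and let $\tau_i=2^i\tau$ and $L_i=4\cdot2^ii^2$ for $i=0,\ldots,h$.

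\emph{The decomposition.} We define functions $S_i=\sum_jw_i(j)W_j^{\tau_i}$, with weights $w_i(j)\in[0,1]$ that vanish for $j>L_i$, and remainders $R_i$. We start with $S_0=W_0^\tau=(P_\tau V)^2$ and $R_0=P_\tau F-S_0$. By (\ref{eq:id1}) and $0\preceq V\preceq I$,
\[
0\preceq R_0=P_\tau\left((V-\tfrac12I)^2\right)-(P_\tau V-\tfrac12I)^2\preceq\tfrac14I .
\]
Given $S_i$, expand $P_{\tau_i}S_i$ by (\ref{eq:id2}). Let $S_{i+1}$ consist of the terms with $j\le L_{i+1}$, and let $R_{i+1}$ consist of the other terms. For $j>L_{i+1}$, Hoeffding's inequality gives
\[
\tilde w_i(j)\le\Pr\left[\mathrm{Bin}(L_{i+1},\tfrac12)\le L_i\right]
\le\exp\left(-4\cdot2^i\,\frac{(2i+1)^2}{(i+1)^2}\right)\le e^{-2\cdot2^{i+1}}.
\]
Set $\rho_0=\frac14$, and $\rho_i=e^{-2\cdot2^i}$ for $i\ge1$. Using (\ref{eq:id1}) again, we obtain
\begin{equation}\label{eq:dec}
P_{k\tau}F=S_h+\sum_{i=0}^hP_{(k-2^i)\tau}R_i,\qquad0\preceq R_i\preceq\rho_iI .
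\end{equation}

\emph{Approximating $S_h$.} Let $t=\tau_h=\eps/2$ and $L=L_h=4kh^2$. We have $S_h=BB^T$, where $B$ is the row of blocks $\sqrt{w_h(|\sigma|)}\,V_\sigma^t$ with $|\sigma|\le L$. By (\ref{eq:id1}), $\|B(y)\|_F\le\sqrt r$ for all $y$. Moreover $B=P_{t/2}B'$, where $B'$ has the blocks
\[
\sqrt{w_h(|\sigma|)}\,(1+e^{-t})^{|\sigma|/2}\,V_\sigma^{t/2}.
\]
Again by (\ref{eq:id1}), $\|B'(y)\|_F\le2^{L/2}\sqrt r$.

We apply Lemma \ref{lem:L4} from the Appendix to $B'$, with $s=\eps/4$. It gives a polynomial $\tilde B$ of degree at most $d$ such that $\|B-\tilde B\|_4\le\sqrt r\,2^{-k}$, where $d=O(L)$ depends only on $\eps$ and $k$. By the Cauchy-Schwarz inequality,
\[
\|S_h-\tilde B\tilde B^T\|_2\le2\|B\|_4\|B-\tilde B\|_4+\|B-\tilde B\|_4^2\le\eta:=3r\,2^{-k}.
\]

\emph{The recursion.} Let $\cK$ be the cone of $\cS_r^+$-valued functions of degree at most $2d$. It contains $\tilde B\tilde B^T$ and is invariant under the noise operators. For an integer $j\ge0$, let $\err(j)$ be the supremum, over all $F$ with $0\preceq F\preceq I$, of the distance from $P_{j\tau}F$ to $\cK$ in the norm $\|\cdot\|_2$. Clearly $\err(j)\le\sqrt r$. For $j>k$, applying $P_{(j-k)\tau}$ to (\ref{eq:dec}) gives
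\[
\err(j)\le\eta+\sum_{i=0}^h\rho_i\,\err(j-2^i).
\]
We have $\sum_i\rho_i\le\frac12$ and $\sum_i\rho_i2^{2^i}\le1$. By induction, $\err(j)\le2\eta+\sqrt r\,2^{k-j}$ for all $j$. Taking $j=2k$ proves the theorem, since the distance to the closed cone $\cK$ is attained. \qed

\section{The lower bound on the size}
\label{sec:size}

Let $\cC=\{Ax:x\in\F^\nu\}$, viewed as a subset of $\{\pm1\}^m$. By Lemma \ref{lem:A}, any $\lfloor\gamma m\rfloor$ coordinates of a random element of $\cC$ are independent and uniform. Hence
\begin{equation}\label{eq:indep}
\E_{y\in\cC}\,f(y)=\E_{y\in\{\pm1\}^m}f(y)\qquad\text{whenever $f$ has degree at most $\gamma m$.}
\end{equation}

\begin{theorem}\label{th:rank}
For each $\eps\in(0,1)$ there is a constant $c_0>0$ such that the following holds for all large $m$. Let $\cB\subseteq\{\pm1\}^m$, and suppose that
\[
\frac{\dist(b,y)}m-\eps=\tr\left(\Lambda(b)Q(y)\right)\qquad(b\in\cB,\ y\in\cC),
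\]
where $\Lambda(b),Q(y)\in\cS_r^+$. Then $\mu:=|\cB|/2^m$ is at most $r^2\exp(-c_0m/\log^2m)$.
\end{theorem}
\proof
We first rescale the factors; cf.\ \cite{BDP}. After restricting to a subspace, we may assume that the ranges of the $Q(y)$ span $\mathbb R^r$. Let $\bar Q$ be a convex combination of the $Q(y)$ of maximum determinant. Replacing $Q$ by $\bar Q^{-1/2}Q\bar Q^{-1/2}$ and $\Lambda$ by $\bar Q^{1/2}\Lambda\bar Q^{1/2}$, we may assume that $\bar Q=I$. The derivative of the determinant in the direction $Q(y)-I$ is nonpositive, so $\tr Q(y)\le r$. Also $\tr\Lambda(b)=\tr(\Lambda(b)\bar Q)\le1$.

Put $\Lambda(b)=0$ for $b\notin\cB$. Let $k=2^h$ be the largest power of two such that $d:=\lceil C_\eps kh^2\rceil\le\gamma m/2$. Then $k=\Omega(m/\log^2m)$. Let $\Pi$ be the orthogonal projection onto the polynomials of degree at most $d$. We estimate
\[
J:=\E_{y\in\cC}\tr\left((\Pi P_\eps\Lambda)(y)\,Q(y)\right)
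\]
in two ways.

By Theorem \ref{th:smooth}, $\Pi P_\eps\Lambda=\Phi+\Delta$, where $\Phi$ is positive semidefinite everywhere, and $\Delta$ has degree at most $d$ and satisfies $\|\Delta\|_2\le7r2^{-k}$. The function $\|\Delta(y)\|_F^2$ has degree at most $\gamma m$. Hence, by (\ref{eq:indep}),
\[
J\ge-r\left(\E_{y\in\cC}\|\Delta(y)\|_F^2\right)^{1/2}=-r\|\Delta\|_2\ge-7r^22^{-k}.
\]

On the other hand, let $f_0(b)=\mathbf 1[b\in\cB]$ and $f_i(b)=b_if_0(b)$. For all $b\in\{\pm1\}^m$ and $y\in\cC$ we have
\[
\tr(\Lambda(b)Q(y))=\left(\tfrac12-\eps\right)f_0(b)-\frac1{2m}\sum_{i=1}^my_if_i(b).
\]
Apply $\Pi P_\eps$ in the variable $b$, and then set $b=y$. This yields
\[
J=\E_{y\in\cC}\left[\left(\tfrac12-\eps\right)(\Pi P_\eps f_0)(y)-\frac1{2m}\sum_{i=1}^my_i\,(\Pi P_\eps f_i)(y)\right].
\]
The expression in brackets has degree at most $d+1\le\gamma m$, so we may average over the whole cube instead. Since $\hat f_0(\emptyset)=\hat f_i(\{i\})=\mu$, we obtain
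\[
J=\mu\left(\tfrac12-\eps-\tfrac12e^{-\eps}\right)\le-\eps\mu/2 .
\]
Thus $\mu\le14r^22^{-k}/\eps$, and the theorem follows. \qed

\subsection*{Proof of Theorem \ref{th:main}}

Let $\cR$ be a relaxation of size $r$, and let
\[
\cB=\{b\in\F^m:\cR(D_b)\ge(4+8\delta)T\}.
\]
We use the standard passage from relaxations to factorizations \cite{Yan,FMPTW,GPT}. By passing to the smallest face of $\cS_r^+$ that contains $\cR$, we may assume that $\cR$ contains a positive definite matrix. SDP duality then gives, for each $b\in\cB$, a matrix $\Lambda_b\succeq0$ such that $\ell_{D_b}(Y)-\cR(D_b)=\tr(\Lambda_bY)$ for all $Y\in\cR$. For $b\in\cB$ and $x\in\F^\nu$ we therefore have
\[
32N\dist(b,Ax)-6\delta T=U(b,x)+\tr(\Lambda_bY_{H_x})+\left(\cR(D_b)-(4+8\delta)T\right).
\]
By Lemma \ref{lem:slack}, the right-hand side is the trace inner product of two block diagonal positive semidefinite matrices of order at most $r+2n^2+1$. One of them depends only on $b$, and the other only on $x$.

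Divide by $32Nm$, and choose one $x$ for each $y=Ax\in\cC$. Theorem \ref{th:rank} with $\eps=9\delta/8$ gives
\[
|\cB|/2^m\le(r+2n^2+1)^2\exp(-c_0m/\log^2m).
\]
If $b$ is far and not in $\cB$, then by Lemma \ref{lem:wiring}
\[
\cR(D_b)<(4+8\delta)T<\tfrac{35}{36}\cdot4.1143\,T\le\tfrac{35}{36}\,TSP(D_b).
\]
Recall (\ref{eq:far}), and that $m=\Theta(n)$. If $c$ is small enough and $r\le\exp(cn/\log^2n)$, then the remaining vectors $b$ form a fraction of at most $\exp(-cn/\log^2n)$. \qed

\section{Relation to known relaxations}
\label{sec:known}

The relaxation of \cite{dKPS} has size $O(n^3)$. The determinant inequality proposed there, and the Held-Karp LP in its flow formulation, also have polynomial size. Level $\ell$ of the Lasserre hierarchy for the quadratic assignment formulation of the TSP has size $n^{O(\ell)}$. Each of these describes a convex set that contains the matrices $X_H$, and sizes add up when such sets are intersected. Theorem \ref{th:main} therefore has the following consequence.

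\begin{corollary}
There is a constant $c'>0$ such that the following holds for all large $n$. Intersect the relaxations above, with $\ell\le c'n/\log^3n$, and add any valid linear matrix inequalities of total order at most $\exp(c'n/\log^2n)$. The resulting relaxation has integrality gap larger than $36/35$ on metric instances.
\end{corollary}

In the other direction, the dynamic program of Bellman \cite{Bellman} and of Held and Karp \cite{HK} is a shortest path problem in an acyclic network with $O(n^22^n)$ arcs. Its flow LP has gap $1$. Thus, for every fixed $\alpha\in[1,36/35]$, the smallest LP or SDP relaxation with gap at most $\alpha$ has size between $\exp(\Omega(n/\log^2n))$ and $\exp(O(n))$.

\section{Concluding remarks}

Theorem \ref{th:main} rules out an approximation scheme for the metric TSP by small semidefinite programs. It does not determine the best gap that polynomial size can achieve. That value lies between $36/35$ and the gap of the Held-Karp LP, and we have no reason to think that our constant is optimal.

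\vspace{0.3cm}

The factor $\log^2n$ enters only through the thresholds $L_i$ in Section \ref{sec:smooth}. A version of Theorem \ref{th:smooth} with degree $O(k)$ would give the size bound $\exp(\Omega(n))$, with the rest of the proof unchanged.

\section*{Appendix: Approximation in the norm $\|\cdot\|_4$}

The following lemma is a dual form of the heat smoothing estimates of Mendel and Naor \cite{MN} and of Eskenazis and Ivanisvili \cite{EI}. The complex domain in the proof goes back to Weissler \cite{Weissler}.

\begin{lemma}\label{lem:L4}
For each $s>0$ there is a number $a_s<1$ with the following property. For every function $B$ on $\{\pm1\}^m$ whose values are real matrices of a fixed shape, and every integer $d\ge0$, there is a polynomial $\tilde B$ of degree at most $d$ such that $\|P_sB-\tilde B\|_4\le a_s^d\,\|B\|_4$.
\end{lemma}
\proof
We work with complex matrices, and take the real part of $\tilde B$ at the end. For $w\in\mathbb C$, let $T_w$ multiply $\hat B(\sigma)$ by $w^{|\sigma|}$. We claim that $T_w$ is a contraction for $\|\cdot\|_4$ whenever $w$ lies in
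\[
\Omega=\{w:|1-w^2|<2(1-|w|^2)\}.
\]
Since $T_w$ is a product of operators that act on one coordinate each, it suffices to consider $m=1$. Let $B(y)=p+yq$ and $u=\tr(p^*q)$. Then
\[
\|T_wB\|_4^4=\|p\|_F^4+|w|^4\|q\|_F^4+2|w|^2\left(\|p\|_F^2\|q\|_F^2+|u|^2\right)+2\,\mathrm{Re}(w^2u^2).
\]
As $|u|\le\|p\|_F\|q\|_F$, it follows for $w\in\Omega$ that
\[
\|B\|_4^4-\|T_wB\|_4^4\ge\left(4(1-|w|^2)-2|1-w^2|\right)|u|^2\ge0 .
\]
This proves the claim.

The set $\Omega$ is open and contains the segment $[0,e^{-s}]$. Choose an open rectangle in $\Omega$ that contains this segment, and a conformal map $\varphi$ of the rectangle onto the unit disc with $\varphi(0)=0$. Put $a_s=|\varphi(e^{-s})|<1$.

Let $\psi$ be a linear functional, of norm at most $1$ with respect to $\|\cdot\|_4$, that vanishes on the polynomials of degree at most $d$. The function $w\mapsto\psi(T_wB)$ is a polynomial divisible by $w^{d+1}$, and it is bounded by $\|B\|_4$ on the rectangle. By the Schwarz lemma, $|\psi(P_sB)|\le a_s^{d+1}\|B\|_4$. The lemma now follows from the Hahn-Banach theorem. \qed

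\end{document}
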